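# Limiting ground-state energy distribution of disordered many-body quantum systems

Claude

*Autonomous unpublished manuscript*

## Abstract

The ground-state energies of small disordered quantum systems are well fitted by a χ² distribution with an adjustable number M of degrees of freedom. We study the thermodynamic limit of these distributions. For Gaussian disorder, we prove that the limit is Gaussian for all finite-range spin systems in one and two dimensions, and for chains with random couplings that decay at least as fast as the inverse distance. No gap, decay of correlations, or uniqueness of the ground state is assumed. The result also holds for the free energy at any temperature and includes the two-dimensional Edwards-Anderson spin glass. For the random-field Heisenberg chain at any disorder strength, we derive the χ² form: M grows linearly with the length L, and the error of the fit is $o(L^{-1/2})$, whereas that of the Gaussian is of order $L^{-1/2}$. For Bose-Hubbard models with random interactions, the limit is the Gumbel distribution.

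## I. Introduction

The sample-to-sample distribution of the lowest energy level has been compared with the Tracy-Widom distribution of random matrices [1] for several many-body models and sparse matrix ensembles [2–4]. Buijsman, Lezama, Leiser, and Santos [3] found numerically that a χ² distribution with matched skewness describes a broad set of systems of up to 16 sites. Their expression comes without an error estimate, and it fails for one Bose-Hubbard model. They left open whether the distributions converge in the thermodynamic limit and how the limit would depend on the model.

The same question has a longer history for classical systems. Wehr and Aizenman [5] showed that the variance of the free energy is extensive and asked for a central limit theorem. Chatterjee [6] proved one for the random-field Ising model, for a wide class of field distributions, with plus or minus boundary conditions in any dimension and arbitrary ones for $d\le2$. His proof needs local expectation values to become insensitive to distant disorder, which for that model follows from monotonicity. He pointed out that no such input is available for spin glasses at low temperature, where Gaussian fluctuations are expected on replica and numerical grounds [7]. Generic quantum ground states present the same obstacle.

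We prove a central limit theorem that uses no information about the states. Its main hypothesis is the Imry-Ma condition [8]: the energy that couples a region to its surroundings is at most of the order of the square root of its volume. When this energy is much smaller, as in short-range chains, a standard decomposition into blocks would suffice. The difficulty lies in the marginal cases, namely two dimensions and chains with random $1/r$ couplings, where the bound on the boundary energy is as large as the fluctuations themselves. To our knowledge, the two-dimensional result is new even for the classical Edwards-Anderson model.

The proof adapts an idea from the theory of the rounding of first-order transitions [9–11], where bounded boundary effects forbid a kink in a convex thermodynamic function. We apply this idea to the number of replicas, in which the free energy is convex by a theorem of Chen [12]. A related statement, that this convexity is strict except for Gaussian variables, appears in Ref. [13].

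We then obtain the leading finite-size correction for the random-field Heisenberg chain and show that the χ² expression reproduces it exactly. We also find that the Bose-Hubbard models of Ref. [3] belong to a different universality class.

Section II reviews the tools. Section III presents the models and the limit theorem, which is derived in Sec. IV. Section V treats the accuracy of the χ² expression, and Sec. VI concludes. The Bose-Hubbard model and supporting estimates are in the appendices.

## II. Energy distributions from Gaussian disorder

We work with $X=-E_0$, where $E_0$ is the ground-state energy. We write $\mathbb E$ for the disorder average and $\kappa_j$ for the $j$th cumulant. The positive constants $c$ and $C$ are independent of the system size.

### A. χ² distribution

Let $\Psi_L$ be the cumulative distribution of $X$ for a system of linear size $L$, shifted and scaled to zero mean and unit variance. The proposal of Ref. [3] is

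$$\Psi_L\approx G_{M_L},\qquad M_L=8/\gamma_L^2,\qquad \gamma_L=\kappa_3/\kappa_2^{3/2},\tag{1}$$

where $G_M$ is the standardized χ² distribution with $M$ degrees of freedom. With $\Phi$ the standard Gaussian distribution, the Edgeworth expansion [14] gives, uniformly in $x$,

$$G_M(x)=\Phi(x)+\sqrt{8/M}\,\rho(x)+o(M^{-1/2}),\qquad \rho(x)=\tfrac16(1-x^2)\Phi'(x).\tag{2}$$

### B. Convex functions of Gaussian variables

For a Lipschitz function $F$ of independent standard Gaussian variables, define

$$\Gamma_F(\lambda)=\lambda^{-1}\ln\mathbb E\,e^{\lambda F},\qquad \Gamma_F(0)=\mathbb EF.$$

This function is real analytic and nondecreasing in $\lambda$. It is monotone in $F$ and additive over independent summands. We use five known facts.

**(F1) Concentration [15].** If $F$ has Lipschitz constant $K$, then $1\le\mathbb E e^{\lambda(F-\mathbb EF)}\le e^{\lambda^2K^2/2}$. Consequently $\|F-\mathbb EF\|_j\le C_jK$ for every $j$.

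**(F2) Convexity [12].** If $F$ is convex, then $\Gamma_F$ is convex on $\mathbb R$.

**(F3) Subadditivity of entropy [15].** Split the variables into groups $B$. Let $F_B$ be $F$ as a function of group $B$, with the other variables frozen. Let $\mathbb E_s$ be the average with weight $e^{sF}/\mathbb Ee^{sF}$. Then

$$\Gamma_F'(s)\le\sum_B\mathbb E_s\,\Gamma_{F_B}'(s).$$

This is the inequality $\mathrm{Ent}(e^{sF})\le\sum_B\mathbb E\,\mathrm{Ent}_B(e^{sF})$, rewritten with Herbst's identity $\mathrm{Ent}(e^{sF})=s^2\Gamma_F'(s)\,\mathbb Ee^{sF}$.

**(F4) Variational bound [12,16].** For a standard Brownian motion $\omega_t$, a progressively measurable square-integrable process $v_t$, and $\lambda>0$,

$$\Gamma_F(\lambda)\ge\mathbb E\Big[F\Big(\omega_1+\lambda\int_0^1v_t\,dt\Big)-\frac\lambda2\int_0^1|v_t|^2dt\Big].$$

**(F5) Ehrhard's inequality [17].** If $F$ is convex, then $x\mapsto\Phi^{-1}(\mathbb P[F\le x])$ is concave.

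## III. Physical systems and their thermodynamic limit

Each site of $\mathbb Z^d$ carries the same finite-dimensional Hilbert space. For a finite region $\Lambda$, consider

$$H_\Lambda=\sum_{\tau:\ \mathrm{supp}\,\tau\subset\Lambda}(A_\tau+g_\tau V_\tau).\tag{3}$$

The $g_\tau$ are independent standard Gaussian numbers. The deterministic Hermitian operators $A_\tau$ and $V_\tau$ act on the set $\mathrm{supp}\,\tau$, which has at most $k$ sites. The list of terms is translation invariant, and finitely many of them lie in any finite region.

When a cube $\Lambda$ is divided into equal cubic tiles, we call a term of $H_\Lambda$ *cut* if it does not lie within one tile. We impose two conditions.

**(C1)** The sum $v=\sum_{\tau:\,0\in\mathrm{supp}\,\tau}\|V_\tau\|^2$ is finite and nonzero.

**(C2)** There is a constant $b>0$ such that, for every cube made of $n$ tiles of side $\ell$,

$$\sum_{\rm cut}\|A_\tau\|+\mathbb E\Big\|\sum_{\rm cut}g_\tau V_\tau\Big\|\le b\,n\,\ell^{d/2}.$$

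For finite-range interactions, the left side is $O(n\ell^{d-1})$, so (C2) holds whenever $d\le2$. This covers the two-dimensional Edwards-Anderson model, with or without longitudinal and transverse fields. Among the models of Ref. [3], it covers the random PXP chain and the spin-1/2 Heisenberg chain

$$H=W\sum_{i=1}^Lh_iS_i^z+\sum_{i=1}^{L-1}\mathbf S_i\cdot\mathbf S_{i+1}.\tag{4}$$

Appendix B verifies (C2), for every $\alpha\ge1$, for the other two spin chains studied there,

$$H=\sum_i h_iS_i^z+\sum_{i<j}\frac{J_{ij}}{|i-j|^\alpha}\,\mathbf S_i\cdot\mathbf S_j,\tag{5}$$

$$H=\sum_i(h_i^zS_i^z+h_i^xS_i^x)+\sum_{i<j}\frac{J_{ij}}{|i-j|^\alpha}\,S_i^zS_j^z.\tag{6}$$

All the parameters $h$ and $J$ are independent standard Gaussian numbers.

**Theorem 1.** *Assume (C1) and (C2). Let $\Lambda$ be a cube of $N=L^d$ sites. Let $X_\Lambda$ be either $-E_0$ or $\beta^{-1}\ln\mathrm{Tr}\,e^{-\beta H_\Lambda}$ at a fixed $\beta>0$. There is $\sigma\in(0,\infty)$ such that, for all real $t$,*

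$$\lim_{L\to\infty}\mathbb E\exp\Big[t\,\frac{X_\Lambda-\mathbb EX_\Lambda}{\sqrt N}\Big]=e^{\sigma^2t^2/2}.\tag{7}$$

*The same limit, with the same $\sigma$, holds in two further cases:*

*(a) Terms with independent couplings and $\sum(\|A_\tau\|+\|V_\tau\|+\|V_\tau\|^2)=o(N)$ are added. This includes periodic and fixed boundary conditions for finite-range models.*

*(b) $E_0$ is the lowest level of Eq. (4) or (5) in the sector of zero magnetization, with $L$ even.*

In particular, $\Psi_L\to\Phi$ uniformly, all moments converge, and $M_L\to\infty$. For these systems, agreement with the Tracy-Widom distribution can only be a finite-size effect.

## IV. Analytical derivation: Gaussian distribution

Both versions of $X_\Lambda$ are convex functions of the Hamiltonian, and hence of the $g_\tau$. They are additive over decoupled regions, and a perturbation changes them by at most its norm. Their squared Lipschitz constant in any group of variables is therefore at most the sum of $\|V_\tau\|^2$ over the group.

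### A. Decoupling of regions

Take a family of disjoint sets $B\subset\Lambda$ and let $H_{\partial B}=H_\Lambda-H_B-H_{\Lambda\setminus B}$. Call a term *crossing* if it occurs in some $H_{\partial B}$. A bar denotes the average over the couplings of all crossing terms. Let $r_B$ be the sum of $\|A_\tau\|$ over the terms of $H_{\partial B}$, and set

$$\delta_B=\bar X_\Lambda-X_B-\bar X_{\Lambda\setminus B}+r_B.$$

**Lemma 1.** *For all values of the remaining couplings,*

$$\delta_B\ge0,\qquad\sum_B\delta_B\le2k\Big(\sum_{\rm crossing}\|A_\tau\|+\mathbb E\Big\|\sum_{\rm crossing}g_\tau V_\tau\Big\|\Big).$$

*Proof.* By Jensen's inequality, setting the random couplings of $H_{\partial B}$ to zero cannot increase $\bar X_\Lambda$. Removing the deterministic part of $H_{\partial B}$ then changes it by at most $r_B$. Thus $\delta_B\ge0$.

The variational principle gives $X_\Lambda-X_B-X_{\Lambda\setminus B}\le-\langle H_{\partial B}\rangle$, where the expectation is in a ground state or the Gibbs state of $H_\Lambda$. The state is the same for all $B$. The sum over $B$ is therefore at most $\|\sum_\tau m_\tau(A_\tau+g_\tau V_\tau)\|$, where $m_\tau\le k$ counts the sets met by the crossing term $\tau$. The function $\mathbb E\|\sum m_\tau g_\tau V_\tau\|$ is even and convex in each $m_\tau$, so replacing $m_\tau$ by $k$ can only increase it. Finally, $\sum_Br_B\le k\sum\|A_\tau\|$. ∎

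### B. The limiting generating function

Now let the sets $B$ be the $n$ tiles of side $\ell$ of a cube $\Lambda$, and write $w=\ell^{d/2}$. The crossing terms are then the cut terms, and $\sum_{\rm cut}\|V_\tau\|^2\le\epsilon_\ell|\Lambda|$, where

$$\epsilon_\ell=\sum_{\tau:\,0\in\mathrm{supp}\,\tau}\|V_\tau\|^2\min\{1,\ d\,\mathrm{diam}(\mathrm{supp}\,\tau)/\ell\}.$$

By (C1), $\epsilon_\ell\to0$. Applying (F1) to the cut couplings, and then (C2), gives

$$|\Gamma_{X_\Lambda}(\lambda)-\Gamma_{\bar X_\Lambda}(\lambda)|\le\tfrac12|\lambda|\epsilon_\ell|\Lambda|,\qquad\Big|\bar X_\Lambda-\sum_BX_B\Big|\le bnw.\tag{8}$$

The $X_B$ are independent. Tiling a cube of side $\ell\ell'$ in two ways thus shows that $\Gamma_{X_B}(\lambda)/|B|$ is a Cauchy sequence in $\ell$. Its limit $\Gamma(\lambda)$ satisfies, for every cube $B$ of side $\ell$,

$$\big|\Gamma_{X_B}(\lambda)-|B|\,\Gamma(\lambda)\big|\le b|B|^{1/2}+\tfrac12|\lambda|\epsilon_\ell|B|.\tag{9}$$

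By (F2), $\Gamma$ is convex. Let $p_-\le p_+$ be its left and right derivatives at zero.

### C. Absence of a kink

The central step is to show that $p_-=p_+$. The idea is that subadditivity of entropy forces some tile, in some environment, to attain the largest possible slope $p_+$ already at the origin. Its generating function must then be linear, which leaves no room for a different slope on the left.

Define $p(t)=p_+t$ for $t\ge0$ and $p(t)=p_-t$ for $t\le0$. Introduce the rescaled variables

$$x_B=\frac{X_B-|B|\Gamma(0)}{w},\qquad f=\frac{\bar X_\Lambda-|\Lambda|\Gamma(0)}{w},\qquad\Delta_B=\frac{\delta_B}{w}.$$

Fix the number $n$ of tiles and let $\ell\to\infty$. We use Eq. (9) for $B$ and for $\Lambda$, together with the first bound in Eq. (8). Uniformly for bounded $t$, they give

$$|\Gamma_{x_B}(t)-p(t)|\le b+o(1),\qquad|\Gamma_f(t)-np(t)|\le b\sqrt n+o(1).\tag{10}$$

Freeze the couplings outside one tile $B$. Up to an additive constant, $f$ then equals

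$$F=x_B+\Delta_B.$$

We call such a function a *section*. It is convex and has Lipschitz constant at most $\sqrt v$. Lemma 1 and (C2) give

$$\Delta_B\ge0,\qquad\sum_B\Delta_B\le2kbn.\tag{11}$$

*Upper bound on the slopes.* For $T>n$, convexity and Eqs. (10) and (11) imply that every section obeys

$$\Gamma_F'(n)\le\frac{\Gamma_F(T)-\Gamma_F(n)}{T-n}\le p_++\frac{2b+2kbn+o(1)}{T-n}.$$

Since $T$ is arbitrary, $\limsup_{\ell\to\infty}\sup_F\Gamma_F'(n)\le p_+$.

*Lower bound on the slopes.* Set $s=n^{-1/4}$. Convexity and Eq. (10) give

$$\frac{\Gamma_f'(s)}n\ge\frac{\Gamma_f(s)-\Gamma_f(0)}{ns}\ge p_+-2bs-o(1).$$

We can therefore choose $\ell=\ell(n)$ so large that, for all sections and all $|t|\le n$,

$$\Gamma_F'(t)\le p_++s,\qquad\frac{\Gamma_f'(s)}n\ge p_+-(2b+1)s,\qquad|\Gamma_{x_B}(t)-p(t)|\le b+1.\tag{12}$$

*Choice of a section.* Pick a tile uniformly at random, and draw the couplings outside it from the measure with weight $e^{sf}$. By (F3) and Eq. (12), the nonnegative quantity $p_++s-\Gamma_F'(s)$ has mean at most $(2b+2)s$. By Eq. (11), the nonnegative quantity $\mathbb E_s[\Delta_B\,|\,\text{outside}]$ has mean at most $2kb$. Markov's inequality then provides a section $F_n$ for which neither exceeds three times its bound. In particular,

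$$\Gamma_{F_n}'(s)\ge p_+-(6b+5)s.\tag{13}$$

With the outside couplings fixed in this way, Jensen's inequality gives

$$\frac{\mathbb Ee^{sx_B}}{\mathbb Ee^{sF_n}}=\mathbb E_s[e^{-s\Delta_B}\,|\,\text{outside}]\ge e^{-6kbs}.$$

Hence $\mathbb EF_n\le\Gamma_{F_n}(s)\le\Gamma_{x_B}(s)+6kb\le C$. Since $\Delta_B\ge0$, we also have

$$\Gamma_{F_n}(t)\ge p(t)-b-1\qquad(|t|\le n).\tag{14}$$

*The limit $n\to\infty$.* The $F_n$ have bounded means and bounded Lipschitz constants. By (F1), a subsequence converges in distribution, and its moment generating functions converge locally uniformly in the complex plane. Along this subsequence, $\Gamma_{F_n}$ converges locally uniformly, with its derivatives, to a convex real analytic function $\Gamma_*$ on $\mathbb R$.

Equation (13) gives $\Gamma_*'(0)\ge p_+$, while Eq. (12) gives $\Gamma_*'\le p_+$ everywhere. Convexity forces $\Gamma_*'=p_+$ on $[0,\infty)$, and analyticity extends this equality to the whole line. For $t<0$, Eq. (14) now reads

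$$\Gamma_*(0)+p_+t\ge p_-t-b-1.$$

Sending $t\to-\infty$ yields $p_+\le p_-$. Thus $\Gamma$ is differentiable at zero, and we define $\sigma^2=2\Gamma'(0)$.

### D. Completion of the proof

Let $\tilde X_N$ be any sequence of convex Lipschitz functions of Gaussian variables such that

$$\mathbb E\tilde X_N/N\to\Gamma(0),\qquad\limsup_{N\to\infty}\Gamma_{\tilde X_N}(\lambda)/N\le\Gamma(\lambda)\quad\text{for all }\lambda.\tag{15}$$

By (F2), the quotient $q_N(\lambda)=[\Gamma_{\tilde X_N}(\lambda)-\Gamma_{\tilde X_N}(0)]/(N\lambda)$ is nondecreasing. For fixed $t\ne0$ and $\eta>0$, it follows that all limit points of $q_N(t/\sqrt N)$ lie between $[\Gamma(0)-\Gamma(-\eta)]/\eta$ and $[\Gamma(\eta)-\Gamma(0)]/\eta$. Letting $\eta\to0$, we obtain

$$\ln\mathbb E\,e^{t(\tilde X_N-\mathbb E\tilde X_N)/\sqrt N}=t^2q_N(t/\sqrt N)\to\sigma^2t^2/2.$$

The choice $\tilde X_N=X_\Lambda$ gives Eq. (7).

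In case (a), $|\tilde X_N-X_\Lambda|\le R$, where $R=\sum(\|A_\tau\|+|g_\tau|\|V_\tau\|)$ runs over the added terms. The variable $R$ is independent of $X_\Lambda$, and $\Gamma_{\pm R}(\lambda)=o(N)$ by (F1), so Eq. (15) holds. Case (b) is checked in Appendix B.

It remains to show that $\sigma>0$, for which we follow the strategy of Ref. [5]. Choose $cN$ disjoint translates $B\subset\Lambda$ of the support of a term with $V_\tau\neq0$. The crossing terms form a subset of those cut by tiles of side one, and dropping terms cannot increase the expected norm. Lemma 1 and (C2) thus give $\sum_B\delta_B\le2kbN$, so $\mathbb E\delta_B\le C$ for at least half of the sets. For each of these, with $g_B$ denoting the couplings inside $B$,

$$\mathbb E[X_\Lambda|g_B]-\mathbb EX_\Lambda\ge X_B-\mathbb EX_B-C.$$

The variable $X_B$ is unbounded above and has a fixed distribution, so the right side exceeds one with a fixed positive probability. By orthogonality, $\mathrm{Var}\,X_\Lambda\ge\sum_B\mathrm{Var}\,\mathbb E[X_\Lambda|g_B]\ge c'N$. This proves Theorem 1. ∎

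## V. Accuracy of the χ² distribution

Since the limit is Gaussian, the value of Eq. (1) depends on whether it captures the deviations at finite size. We show that it does for the Heisenberg chain.

**Theorem 2.** *Let $E_0$ be the lowest level of Eq. (4) in the full Hilbert space. For every $W>0$, the ratio $M_L/L$ converges to a number $m(W)\in(0,\infty)$, and*

$$\sup_x|\Psi_L(x)-G_{M_L}(x)|=o(L^{-1/2}),\qquad\sup_x|\Psi_L(x)-\Phi(x)|=\frac{1+o(1)}{3\sqrt{\pi M_L}}.\tag{16}$$

*At strong disorder,*

$$m(W)=\frac{4(\pi-2)^3}{(4-\pi)^2}+O(1/W),\tag{17}$$

*where the leading term is approximately 8.08.*

The proof has three steps.

*Growth of the cumulants.* Rare stretches of strong fields nearly disconnect the chain. Appendix C uses this to show that, for some $\theta>0$,

$$\kappa_2/L\to c_2,\qquad\kappa_3/L\to c_3,\qquad\kappa_j=O(L^{(j-1)/2-\theta})\quad(j\ge4).\tag{18}$$

It also shows that $c_j=\kappa_j(W|h_1|/2)+O(W^{j-1})$ for $j=2,3$ and $W\ge1$. Theorem 1 gives $c_2=\sigma^2>0$.

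*Positivity of $c_3$.* Fact (F2) already implies $\kappa_3\ge0$, but we need a quantitative version.

**Lemma 2.** *Let $F$ be a convex Lipschitz function of a standard Gaussian vector $g\in\mathbb R^n$. Then*

$$\kappa_3(F)\ge\frac{\big(\mathbb E[(|g|^2-n)F]\big)^3}{4n^2}.$$

*Proof.* Convolution with a narrow Gaussian approximates $F$ uniformly, so we may assume that its derivatives are bounded. Write $g=\omega_1$ and define

$$v_t=\mathbb E[\nabla F(\omega_1)|\omega_t],\qquad K_t=\mathbb E[\nabla^2F(\omega_1)|\omega_t],\qquad U=\int_0^1v_t\,dt.$$

The matrices $K_t$ are positive semidefinite, and $\mathrm{tr}K_0=\mathbb E[(|g|^2-n)F]$. Itô's formula gives $\mathrm{Var}F=\mathbb E\int_0^1|v_t|^2dt=\mathbb E[U\cdot\nabla F]$.

Insert this process $v_t$ in (F4) and expand both sides in $\lambda$. The left side is $\mathbb EF+\lambda\kappa_2/2+\lambda^2\kappa_3/6+O(\lambda^3)$. The terms of order zero and one on the two sides coincide, so the second-order terms give

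$$\kappa_3\ge3\,\mathbb E[U\cdot K_1U].$$

Let $\xi=\sqrt3\int_0^1(1-2t)\,d\omega_t$. This is a standard Gaussian vector whose covariance with $\omega_t$ is $\sqrt3\,t(1-t)$ times the identity. It is independent of $\omega_1$, so $\mathbb E[\xi\cdot K_1\xi]=\mathrm{tr}K_0$. Gaussian integration by parts and Jensen's inequality give

$$\mathbb E[\xi\cdot K_1U]=\sqrt3\int_0^1t(1-t)\,\mathbb E\,\mathrm{tr}K_t^2\,dt\ge\frac{\mathrm{tr}K_0^2}{\sqrt{12}}\ge\frac{(\mathrm{tr}K_0)^2}{\sqrt{12}\,n}.$$

The Cauchy-Schwarz inequality then yields $\mathbb E[U\cdot K_1U]\ge(\mathrm{tr}K_0)^3/(12n^2)$. ∎

To apply the lemma, consider the convex function $f_i(t)=\mathbb E[X|h_i=t]$. Each bond has norm $3/4$, so removing the bonds at site $i$ shows that $|f_i(t)-W|t|/2-\mathrm{const}|\le3/2$. For $T=12/W$, this implies $f_i(T)+f_i(-T)-2f_i(0)\ge WT/2$. The positive measure $f_i''$ therefore has mass at least $W/2$ in $[-T,T]$, and

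$$\mathbb E[(h_i^2-1)X]=\int\Phi'(t)\,f_i''(dt)\ge\tfrac12W\,\Phi'(12/W).$$

Lemma 2 now gives $c_3>0$. Hence $M_L/L\to8c_2^3/c_3^2=m(W)$. Equation (17) follows from $\kappa_2(|h_1|)=1-2/\pi$ and $\kappa_3(|h_1|)=\sqrt{2/\pi}\,(4/\pi-1)$.

*From cumulants to the distribution.* Cumulant estimates alone do not usually control a distribution function to order $L^{-1/2}$. Here convexity supplies the missing regularity. Appendix D combines Eq. (18) with (F5) to prove that

$$\sup_x|\Psi_L(x)-\Phi(x)-\gamma_L\rho(x)|=o(\gamma_L).\tag{19}$$

Comparing with Eq. (2), and using $\max|\rho|=1/(6\sqrt{2\pi})$, gives Eq. (16). ∎

Theorem 2 suggests an interpretation of the data of Ref. [3]. The Tracy-Widom skewness corresponds to $M\approx93$, and the strong-disorder law $M\approx8.08L$ passes through this value at about a dozen sites. That is the range of sizes where the resemblance was observed, with $M\approx106$ reported for $W=8$ and $L=16$. The comparison is only indicative, because those data refer to the sector of zero magnetization.

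## VI. Conclusions

We showed that the ground-state energy and the free energy of spin systems with Gaussian disorder have Gaussian fluctuations under the Imry-Ma condition, including its marginal cases. This answers the convergence question of Ref. [3] for its short-range spin chains and for its long-range ones with $\alpha\ge1$. It also gives the central limit theorem sought in Refs. [5,6] for finite-range models with Gaussian disorder in two dimensions, whether classical or quantum.

The status of the χ² expression depends on the model. For the Heisenberg chain it is exact through the first correction to the Gaussian. For the Bose-Hubbard models its error does not vanish, because the energy is controlled by a single extreme coupling (Appendix A).

Our theorems do not cover spin models with $\alpha<1$, dimensions $d\ge3$, or non-Gaussian disorder. All-to-all couplings may behave quite differently: for the classical Sherrington-Kirkpatrick model at low temperature, a recent preprint reports a limiting law with variance of order $N^{1/3}$ [18]. We also have no convergence rate in the marginal cases, and we have not proved Theorem 2 at fixed magnetization.

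## Appendix A: Bose-Hubbard limit

Consider $L$ bosons on $L$ sites, with standard Gaussian $U_i$ and

$$H=\sum_i\frac{U_i}2n_i(n_i-1)-\sum_{i<j}\frac{J_{ij}}{|i-j|^\alpha}(a_i^\dagger a_j+a_j^\dagger a_i).$$

**Theorem 3.** *Let $\alpha\ge0$, and let the $J_{ij}$ be either independent standard Gaussian numbers or all equal to one. Then $\Psi_L$ converges, with all moments, to the standardized Gumbel distribution. Moreover, $M_L\to\pi^6/[108\,\zeta(3)^2]\approx6.16$, and $\sup_x|\Psi_L-G_{M_L}|$ has a positive limit.*

*Proof.* Let $u=\max_i(-U_i)$, and let $\mathsf T$ be the one-particle hopping matrix. Placing all bosons on the most attractive site bounds $X$ from below. The inequality $\sum n_i(n_i-1)\le L(L-1)$ bounds it from above. Together they give

$$0\le\frac{2X}{L(L-1)}-u\le\max(-u,0)+\frac{2\|\mathsf T\|}{L-1}.\tag{A1}$$

We claim that each moment of this difference is bounded by a negative power of $L$. The event $u<0$ has probability $2^{-L}$. For Gaussian $J_{ij}$, the norm $\|\mathsf T\|$ is $O(\sqrt L)$ in every moment, since the entries are independent with variance at most one. For $J_{ij}=1$ and $\alpha>0$, the row sums give $\|\mathsf T\|=O(L^{1-\alpha}+\ln L)$. The claim follows in these cases.

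For $J_{ij}=1$ and $\alpha=0$, let $z=\sqrt{2\ln L}$ and $I=\{i:-U_i>z/2\}$. Gaussian tail bounds show that $|I|\le L^{7/8}$ and $u\ge3z/4$, except on an event of probability $O(L^{-1/8})$. Write $a_I=\sum_{i\in I}a_i$, and let $r$ be the number of bosons outside $I$. Minus the hopping term is at most $2a_I^\dagger a_I+2a_{I^c}^\dagger a_{I^c}\le2|I|L+2Lr$. Thus

$$-H\le\frac u2(L-r)(L-r-1)+\frac z4r(r-1)+2Lr+2L^{15/8}.$$

The right side is convex in $r\in[0,L]$, and for large $L$ its larger endpoint value is at $r=0$. The difference in Eq. (A1) is then $O(L^{-1/8})$. On the exceptional event we use Eq. (A1) with $\|\mathsf T\|\le L$. This proves the claim.

After centering, $zu$ converges to the Gumbel distribution with all moments [19], and the claim transfers this convergence to $X$. The Gumbel skewness $12\sqrt6\,\zeta(3)/\pi^3$ gives the limit of $M_L$. The two limiting distributions differ, because the Gumbel distribution has full support and a χ² distribution does not. ∎

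## Appendix B: Verification of the hypotheses

*Long-range couplings.* Condition (C1) is immediate for Eqs. (5) and (6). For (C2), fix one spin component and a scale $r=1,2,4,\dots$, and consider the cut bonds with $r\le|i-j|<2r$. These operators commute. If there are $m$ such bonds on $q$ sites, the norm of their sum is the largest absolute value of $2^q$ centered Gaussian variables, each of variance at most $mr^{-2\alpha}$. Its mean is at most $Cr^{-\alpha}\sqrt{qm}$.

For $r\le\ell$, we have $q\le Cnr$ and $m\le Cnr^2$, which gives $Cnr^{3/2-\alpha}$. For $r>\ell$, we have $q\le n\ell$ and $m\le n\ell r$, which gives $Cn\ell r^{1/2-\alpha}$. When $\alpha\ge1$, the sum over scales and components is at most $Cn\sqrt\ell$.

*Zero magnetization.* Let $X^0$ be minus the lowest energy in this sector. It is convex and Lipschitz, and $X^0\le X$. To obtain Eq. (15), it suffices to show that $\liminf\mathbb EX^0/L\ge\Gamma(0)$.

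Cover a fraction $1-\eta+o(1)$ of the chain with tiles of length $\ell$. Put each tile in a ground state of definite magnetization, chosen uniformly among the values present in its ground space. By the spin-flip symmetry of the ensemble, these independent magnetizations have mean zero. With probability tending to one, their sum can therefore be canceled by orienting the remaining spins along $\pm z$. Otherwise use a fixed Néel state, which affects the mean energy by $o(L)$.

This trial state is independent of all random couplings not contained in a tile, so those terms have zero mean. The deterministic terms not contained in a tile contribute at most $C(\eta+1/\ell)L$. Hence

$$\liminf_{L\to\infty}\mathbb EX^0/L\ge(1-\eta)\,\mathbb EX_B/\ell-C(\eta+1/\ell).$$

Now let $\ell\to\infty$ and $\eta\to0$.

*PXP chain.* The Hamiltonian is $\sum_iJ_iP_{i-1}\sigma_i^xP_{i+1}$, where $P_i$ projects on spin down. Its end terms fall under case (a). Forbidding adjacent up spins does not change $E_0$. Indeed, such spins are frozen together with their neighbors, and turning them down leaves the expectation value of $H$ unchanged.

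## Appendix C: Cumulants of the Heisenberg chain

*Barriers.* Let $\psi$ be a ground state of Eq. (4), and set $n_i=S_i^z+1/2$ and $y_i=\langle n_i\rangle^{1/2}$. The vector $S_i^-\psi$ cannot have energy below $E_0$, so

$$0\le\langle S_i^+[H,S_i^-]\rangle=-Wh_i\langle n_i\rangle-\sum_{j=i\pm1}\Big(\langle n_iS_j^z\rangle+\tfrac12\langle S_i^+S_j^-\rangle\Big).$$

By the Cauchy-Schwarz inequality, $(Wh_i-1)y_i\le(y_{i-1}+y_{i+1})/2$, where missing neighbors count as zero. Call a run of $2q+1$ sites with $Wh_i\ge3$ a *barrier*. Iterating the inequality gives $y_i\le2^{-q}$ at its center.

Let $\Pi$ project on spin down at the centers of one or two barriers. Then $\|(1-\Pi)\psi\|\le2^{1-q}$. At most four bonds fail to commute with $\Pi$, so

$$\langle\Pi\psi|(H-E_0)|\Pi\psi\rangle=-\langle\psi|\Pi H(1-\Pi)|\psi\rangle\le3\cdot2^{1-q}.$$

For $q\ge2$, freezing these spins therefore changes $E_0$ by $O(2^{-q})$. The frozen chain splits exactly into decoupled pieces.

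*Locality of a cut.* Split the chain into two parts of lengths $L_1+L_2=L$. Write $X=Y+D$, where $Y$ is the sum of the values of $X$ for the two parts, so that $|D|\le3/4$. Call the sites within distance $r=\lceil\sqrt L\rceil$ of the cut the *window*.

Suppose that the window contains a barrier on each side on which the chain extends beyond it. Freeze the barrier centers in the whole chain and in both parts. The outer pieces cancel in $D$, so $D$ is within $O(2^{-q})$ of a function of the fields in the window.

Let $p_0=\mathbb P[\min(W,1)\,h_1\ge3]$, and take the largest $q$ with $p_0^{2q+1}\ge r^{-1/2}$. Then $2^{-q}$ decays as a power of $r$. The probability that a required barrier is missing is at most $2\exp(-r^{-1/2}\lfloor r/(2q+1)\rfloor)$. With $D'=\mathbb E[D\,|\,\text{window}]$, we conclude that

$$\|D-D'\|_2\le CL^{-\theta}$$

for some $\theta\in(0,1/4]$. Small $L$ is covered by enlarging $C$. Both constants are uniform for $W\ge1$.

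*Cumulants.* Let $Y'$ be the average of $Y$ over the fields in the window. It is independent of $D'$. By (F1), $Y-\mathbb EY$ is $O(W\sqrt L)$ and $Y-Y'$ is $O(WL^{1/4})$ in every moment.

Expand $\kappa_j(Y+D)-\kappa_j(Y)$ by multilinearity and apply Hölder's inequality. Terms with at least two entries $D$ are $O(L^{(j-2)/2})$. In the term with one entry $D$, replacing $Y$ by $Y'$ and $D$ by $D'$ costs $O(L^{(j-1)/2-\theta})$. The resulting joint cumulant vanishes by independence. Thus, for $j\ge2$,

$$|\kappa_j(L_1+L_2)-\kappa_j(L_1)-\kappa_j(L_2)|\le C_jL^{(j-1)/2-\theta},$$

with $C_j=O(W^{j-1})$ for $W\ge1$.

For $j=2,3$, the exponent is below one, so $\kappa_j(L)/L$ converges by the approximate subadditivity lemma [20]. Summing along powers of two gives $|c_j-\kappa_j(1)|\le C\,C_j$, and a single site has $X=W|h_1|/2$. For $j\ge4$, the exponent exceeds one, and repeated bisection gives the last estimate in Eq. (18).

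## Appendix D: Uniform error estimate

We prove Eq. (19), starting from the sign-change property used in van Zwet's comparison of skewness [21]. Define

$$\rho_L=(\Psi_L-\Phi)/\gamma_L,\qquad u_L(x)=\Phi^{-1}(\Psi_L(x))-x.$$

By Eq. (18) and $c_3>0$, all standardized cumulants of order at least four are $o(\gamma_L)$. Expressing moments through cumulants and integrating by parts gives, for every polynomial $P$,

$$\int P\rho_L\,dx\to-\frac16\int P''\,\Phi'\,dx=\int P\rho\,dx.\tag{D1}$$

*Weak convergence.* By (F5), $u_L$ is concave, so the set where $\rho_L\ge0$ is an interval. There is thus a polynomial $Q_L$ of degree at most two, with coefficient vector of unit length, such that $Q_L\rho_L\ge0$. It suffices to prove Eq. (19) along any subsequence on which $Q_L$ converges, say to $Q\ne0$.

By Eq. (D1), the moments of the positive measures $Q_L\rho_L\,dx$ converge to those of $Q\rho\,dx$. These limits grow like Gaussian moments. Every weak limit therefore has an entire Fourier transform, equal to that of $Q\rho$. Hence $Q_L\rho_L\,dx\to Q\rho\,dx$ weakly. Positivity forces $Q=c(1-x^2)$ with $c>0$.

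*Convergence on bounded sets.* Theorem 1 gives $u_L\to0$ locally uniformly. By the mean value theorem, $\rho_L=(u_L/\gamma_L)\,\Phi'\,[1+o(1)]$ on bounded sets. On every compact interval $I$ that avoids $\pm1$, weak convergence then implies

$$\int_Iu_L/\gamma_L\,dx\to\int_I(1-x^2)/6\,dx.$$

The value of a concave function at $x$ is at least its average over $[x-\eta,x+\eta]$. It is at most $2A(\eta)-A(2\eta)$, where $A(\eta)$ is the average over $[x+\eta,x+2\eta]$. Thus $u_L/\gamma_L\to(1-x^2)/6$ for all $x\ne\pm1$. Concavity makes this convergence locally uniform on $\mathbb R$, and so $\rho_L\to\rho$ locally uniformly.

*Tails.* For large $L$, we have $u_L(0)>0>u_L(\pm2)$. By concavity, $u_L$ is negative for $|x|\ge2$, and its absolute value grows outward. There, $\gamma_L|\rho_L(x)|$ is the Gaussian mass of the interval $[x+u_L(x),x]$.

Moving $x$ outward by $s\le1/|x|$ translates this interval and can only lengthen it. The translation retains at least a fraction $e^{-2}$ of the mass. For $x\ge2$, this follows from $\Phi'(t+s)/\Phi'(t)\ge e^{-xs-s^2/2}$ for $t\le x$. For $x\le-2$, it follows from Jensen's inequality, since the conditional Gaussian mean on the interval is at least $x-1/|x|$. Integrating over $s$ gives

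$$|\rho_L(x)|\le\frac{e^2}{|x|}\int_{|y|\ge2}y^2|\rho_L(y)|\,dy\le\frac C{|x|}\int Q_L\rho_L\,dy\le\frac{C'}{|x|}.$$

Together with the convergence on bounded sets, this shows that $\rho_L\to\rho$ uniformly, which is Eq. (19).
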